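\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,mathrsfs}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\DeclareMathOperator{\vol}{vol}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\dd}{\,\mathrm{d}}

\begin{document}
\title[Weyl remainder and decoupling]{The Weyl remainder for balls and decoupling on the space of lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\mathscr{B}\subset\R^d$ ($d\geq 2$) be a ball. We prove that the remainder in the two-term Weyl formula for the Dirichlet Laplacian on $\mathscr{B}$ is
\begin{equation*}
O_\epsilon\left(\mu^{d-2+\frac{1033}{1668}+\epsilon}\right),
\end{equation*}
and we give an essentially sharp upper bound for the number of eigenfrequencies in a window of length $\mu^{-2/5}$. The exponent $1033/1668=0.61930\ldots$ also improves the best known one in the Gauss circle problem.
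\end{abstract}

\maketitle

\section{Introduction}\label{sec1}

Let $\mathscr{B}\subset\R^d$ ($d\geq2$) be a ball, let $\mu_1^2<\mu_2^2\leq\cdots$ be its Dirichlet eigenvalues, and put $\mathscr{N}_\mathscr{B}(\mu)=\#\{k:\mu_k\leq\mu\}$. The Weyl remainder is defined by
\begin{equation*}
\mathscr{N}_\mathscr{B}(\mu)=\frac{\omega_d}{(2\pi)^{d}}\vol(\mathscr{B})\mu^d-\frac{\omega_{d-1}}{4(2\pi)^{d-1}}\vol(\partial\mathscr{B})\mu^{d-1}+\mathscr{R}_\mathscr{B}(\mu),
\end{equation*}
where $\omega_k$ is the volume of the unit ball of $\R^k$. The general theorem of Ivrii \cite{Ivrii} gives $\mathscr{R}_\mathscr{B}(\mu)=o(\mu^{d-1})$. One asks for which $\theta$
\begin{equation}
\mathscr{R}_\mathscr{B}(\mu)=O_\epsilon\left(\mu^{d-2+\theta+\epsilon}\right).\label{goal}
\end{equation}
Eswarathasan, Polterovich and Toth \cite{EPT} showed that $\theta\geq1/2$ is necessary, and $\theta=1/2$ is expected.

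For the disk, $\theta=2/3$ is due to Kuznetsov and Fedosov \cite{KF} and Colin de Verdi\`ere \cite{CdV}. The value $131/208=0.62980\ldots$ from Huxley's work \cite{Huxley} on lattice points was reached in \cite{GMWW} for $d=2$ and by Guo \cite{Guo} for $d\geq3$. The best result so far, $\theta=0.62896\ldots$, is due to Guo, Jiang, Wang and Yang \cite{GJWY} and rests on the work of Li and Yang \cite{LY}. In the Gauss circle problem the corresponding exponent of the radius has since been lowered to $209/335=0.62388\ldots$ by Cen, Gao, Zhang and Zhang \cite{CGZZ} and to $293/470=0.62340\ldots$ by Wang \cite{Wang}. These two papers treat reciprocal phases, which are not the phases that occur for balls.

The purpose of this paper is to go below all of these exponents. From now on
\begin{equation*}
\theta=\frac{1033}{1668}=0.619304\ldots.
\end{equation*}

\begin{theorem}\label{ball-thm}
The bound \eqref{goal} holds with this $\theta$ for every $d\geq2$.
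\end{theorem}

In short windows we can go further.

\begin{theorem}\label{window-thm}
If $d\geq2$, $\mu\geq1$ and $\mu^{-2/5}\leq\delta\leq1$ then
\begin{equation*}
\mathscr{N}_\mathscr{B}(\mu+\delta)-\mathscr{N}_\mathscr{B}(\mu)=O_\epsilon\left(\delta\mu^{d-1+\epsilon}\right).
\end{equation*}
\end{theorem}

By Weyl's law this is sharp apart from the $\epsilon$. Both theorems come from a result on general curves. We call a smooth function $F:\R\to\R$ \emph{admissible at scale $M$} if
\begin{equation}
|F''|\asymp M^{-1}\quad\textrm{and}\quad F^{(j)}=O_j\left(M^{1-j}\right)\quad(j\geq3).\label{admissible}
\end{equation}
It is enough to know \eqref{admissible} on a $cM$-neighborhood of the interval of summation, since $F''$ can then be joined to $\pm M^{-1}$ by a cutoff function.

\begin{theorem}\label{lattice-thm}
Let $F$ be admissible at scale $M\geq1$, let $\mathcal{I}$ be an interval of length $O(M)$, and let $\psi(x)=x-\lfloor x\rfloor-1/2$. Then
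\begin{equation}
\sum_{m\in\mathcal{I}}\psi(F(m))=O_\epsilon\left(M^{\theta+\epsilon}\right)\label{psi-bound}
\end{equation}
and, for every $\delta\geq0$,
\begin{equation}
\#\{m\in\mathcal{I}:\|F(m)\|\leq\delta\}=O_\epsilon\left(\delta M^{1+\epsilon}+M^{3/5+\epsilon}\right).\label{near-bound}
\end{equation}
\end{theorem}

The exponent $3/5$ is the one that Swinnerton-Dyer \cite{SD} obtained for lattice points lying exactly on a $C^3$ curve. The error term in the circle problem with radius $\mu$ equals $-8\sum_{0<m\leq\mu/\sqrt2}\psi(\sqrt{\mu^2-m^2})+O(1)$, so \eqref{psi-bound} has the following consequence.

\begin{corollary}
$\#\{(m,n)\in\Z^2:m^2+n^2\leq\mu^2\}=\pi\mu^2+O_\epsilon(\mu^{\theta+\epsilon})$.
\end{corollary}

We use the reduction of Guo \cite{Guo} from eigenvalues to lattice points without change. The new work is in Theorem \ref{lattice-thm}. As in Iwaniec and Mozzochi \cite{IM}, we cut the curve into short arcs and count coincidences between them. We regard each arc as one fixed parabolic arc seen against a varying affine lattice. Small motions of the lattice produce the twisted cubic in frequency space, and they preserve the invariant measure on the space of affine lattices. This allows us to apply $L^{12}$ decoupling repeatedly, down to the scale at which the arc is straight. As a result the Fourier modes of $\psi$ of size $H\leq M^{2/5}$ contribute essentially at most $M^{2/3}H^{-1/6}$ to \eqref{psi-bound}. The estimate of \cite{CGZZ}, which comes from the cone in $\R^3$, corresponds to $M^{19/30}H^{-1/30}$. Our weighted inequality is a form of the refined decoupling of Guth, Iosevich, Ou and Wang \cite{GIOW} (see also \cite{CLPY}). Linearizing in small steps is an idea of Pramanik and Seeger \cite{PS} and Beltran, Hickman and Sogge \cite{BHS}.

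For smaller $H$ we use Vinogradov's shifts in the form given by Heath-Brown \cite{HB}. The expansion to degree six, and the reduction of the resulting pair count to lattice points near a surface, appear for monomial phases in \cite{CGZZ}. Wang \cite{Wang} exploited the smallness of the fifth Taylor coefficient through the small cap theory of Jeong and Oh \cite{JO}. We work with general phases and use a recursion over the length of the shift instead. The only decoupling theorem that we need is that of Bourgain, Demeter and Guth \cite{BDG}.

We do not reach the conjectured exponent $1/2$. Our two estimates meet at $H=M^{79/278}$, and this is what keeps \eqref{psi-bound} above the exponent $3/5$ of \eqref{near-bound}.

We write $e(x)=\exp(2\pi ix)$, and $\|x\|$ is the distance from $x$ to $\Z$. The symbols $\lesssim$, $\asymp$ and $O$ have their usual meaning. Their constants may depend on $\epsilon$, $d$ and the constants in \eqref{admissible}. In Sections \ref{sec2}--\ref{sec4} and the appendices, $\epsilon$ is small and fixed, $M$ is large, $B$ is the least power of $2$ exceeding $M^\epsilon$, and $r=B^7$. We write $f\lessapprox g$ if $f\lesssim M^{C\epsilon}g$ with an absolute constant $C$. A quantity is \emph{negligible} if it is $O_E(M^{-E})$ for every $E$.

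Section \ref{sec2} contains the decoupling inequality and two elementary lemmas. In Sections \ref{sec3} and \ref{sec4} we estimate exponential sums and prove Theorem \ref{lattice-thm}. Section \ref{sec5} recalls the passage from eigenvalues to lattice points, and Section \ref{sec6} completes the proofs of Theorems \ref{ball-thm} and \ref{window-thm}. Two counting lemmas are proved in the appendices.

\section{A weighted decoupling inequality}\label{sec2}

Let $\gamma_k(t)=(t,\ldots,t^k)$ and $p_k=k(k+1)$. Divide $[0,1]$ into $B$ equal intervals $\tau$, and let $3\tau$ be the concentric interval of triple length. The theorem of Bourgain, Demeter and Guth \cite{BDG} (see \cite[Theorem 1.2 and Lemma 3.6]{GLYZ} for this form) states that if $\widehat{f_\tau}$ is supported in the $B^{-k}$-neighborhood of $\gamma_k(3\tau)$ for each $\tau$, then
\begin{equation}
\Big\|\sum_\tau f_\tau\Big\|_{L^{p_k}(\R^k)}^{p_k}\lesssim B^\epsilon\Big(\sum_\tau\|f_\tau\|_{L^{p_k}(\R^k)}^2\Big)^{p_k/2}.\label{BDG}
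\end{equation}

\begin{lemma}\label{step}
Let $2\leq k\leq6$ and $p=p_k$, and fix $A>0$. Let $X_0\subset X_1\subset X_2$ be sets of measure at most $M^A$ in a measure space. Let $T_y$ $(y\in\R^k$, $|y|\leq2r)$ be a measurable family of invertible measure preserving maps with $T_y^{-1}X_0\subset X_1$ and $T_yX_1\subset X_2$. Let $U=\sum_\tau U_\tau$ and $G,G_\tau\geq M^{-A}$ be functions such that the following hold for each $x\in X_1$.
\begin{enumerate}
\item Up to a unimodular factor independent of $\tau$,
\begin{equation*}
U_\tau(T_yx)=\sum_nc_n(y)e(y\cdot\gamma_k(t_n)),
\end{equation*}
where there are at most $M^A$ terms, $t_n\in3\tau$ and $\partial^\alpha c_n=O_\alpha(r^{-|\alpha|})$.
\item $\sum_\tau\sup_yG_\tau(T_yx)\leq\inf_yG(T_yx)$.
\end{enumerate}
Then, up to a negligible error,
\begin{equation*}
\int_{X_0}|U|^pG^{1-p/2}\lesssim B^\epsilon\sum_\tau\int_{X_2}|U_\tau|^pG_\tau^{1-p/2}.
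\end{equation*}
\end{lemma}

\begin{proof}
Fix $x\in X_1$ and multiply the sums in (1) by a smooth cutoff to $|y|\leq2r$ that equals $1$ for $|y|\leq r$. The Fourier transform of the $n$th term decays rapidly outside the $r^{-1}$-neighborhood of $\gamma_k(t_n)$. Since $B^{-k}\geq B/r$, truncating it to the $B^{-k}$-neighborhood causes a negligible error in $L^p$. Put $a_\tau^p=\int_{|y|\leq2r}|U_\tau(T_yx)|^p\dd y$ and $g_\tau=\sup_yG_\tau(T_yx)$. By \eqref{BDG} and H\"older's inequality, up to a negligible error,
\begin{equation*}
\int_{|y|\leq r}|U(T_yx)|^p\dd y\lesssim B^\epsilon\Big(\sum_\tau a_\tau^2\Big)^{p/2}\leq B^\epsilon\Big(\sum_\tau g_\tau\Big)^{p/2-1}\sum_\tau a_\tau^pg_\tau^{1-p/2}.
\end{equation*}
By (2) this gives
\begin{equation*}
\int_{|y|\leq r}\big(|U|^pG^{1-p/2}\big)(T_yx)\dd y\lesssim B^\epsilon\sum_\tau\int_{|y|\leq2r}\big(|U_\tau|^pG_\tau^{1-p/2}\big)(T_yx)\dd y
\end{equation*}
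with a negligible error. Now integrate over $x\in X_1$ and use that each $T_y$ preserves the measure.
\end{proof}

We shall iterate this lemma $O(1/\epsilon)$ times, with a total loss $\lessapprox1$. The next lemma takes the place of the double large sieve.

\begin{lemma}\label{sieve}
Let $\Psi$ and finitely many $\chi_i$ be nonnegative functions on a measure space. Suppose that $m_i>0$ and that $\sum_j\chi_j(x)\leq m_i$ whenever $\chi_i(x)>0$. Then
\begin{equation*}
\sum_i\Big(\int\Psi\chi_i\Big)^{1/2}\leq\Big(\sum_im_i\Big)^{1/2}\Big(\int\Psi\Big)^{1/2}.
\end{equation*}
\end{lemma}

\begin{proof}
We have $\sum_i\chi_i/m_i\leq1$ pointwise. Apply the Cauchy--Schwarz inequality.
\end{proof}

\begin{lemma}\label{farey}
Let $0<s\leq1$ and $sY\lesssim1$. Let $\mathcal{T}$ be a family of points in a fixed bounded interval, with $O(1)$ points in each interval of length $s$. Put
\begin{equation*}
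n(t)=\#\{(a,q)\in\Z^2:1\leq q\leq Y,\ |a-tq|\leq CsY\}.
\end{equation*}
Then
\begin{equation*}
\sum_{t\in\mathcal{T}}n(t)\lesssim Y^2\quad\textrm{and}\quad\sum_{t\in\mathcal{T}}n(t)^2\lesssim(1+sY^2)Y^2\log(2+Y).
\end{equation*}
\end{lemma}

\begin{proof}
For each $q$ only $O(q)$ values of $a$ occur, each for $O(Y/q)$ points $t$. This proves the first bound.

Order the primitive vectors counted by $n(t)$ by slope. Consecutive ones span disjoint triangles of area at least $1/2$ in a convex set of area $O(sY^2)$, so there are $O(1+sY^2)$ of them. The number of multiples of a primitive $(a,q)$ that are counted is
\begin{equation*}
j(t)\lesssim\frac Yq\min\Big\{1,\frac{s}{|t-a/q|}\Big\},
\end{equation*}
so $\sum_tj(t)^2\lesssim Y^2/q^2$. The second bound follows from the Cauchy--Schwarz inequality and summation over $(a,q)$.
\end{proof}

\section{Exponential sums of high frequency}\label{sec3}

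Let $F$ and $\mathcal{I}$ be as in Theorem \ref{lattice-thm}. To estimate $\sum_me(hF(m))$ we may change the sign of $F$, translate $m$ by an integer, and add a linear function with integer coefficients. So we assume that $F''<0$, $\mathcal{I}\subset[0,CM]$ and $|F(0)|,|F'(0)|\leq1$. Let $x(t)$ be the inverse function of $F'$, and define $\phi$ by
\begin{equation*}
M\phi(t)=F(x(t))-tx(t).
\end{equation*}
Then $M\phi'(t)=-x(t)$, $\phi''\asymp1$, and each derivative of $\phi$ is bounded on bounded sets. Put
\begin{equation*}
S(H)=\sum_h\beta(h/H)\sum_{n:\,n/h\in J}e\big(Mh\phi(n/h)\big).
\end{equation*}
Here $J$ is any subinterval of a fixed bounded interval, and $\beta$ ranges over a bounded set of smooth functions supported in $[1,2]$. Our estimates are uniform in both. For $1\leq h\leq2M^{2/5}$ van der Corput's transformation \cite[Lemma 3.6]{GK} gives
\begin{equation*}
\sum_{m\in\mathcal{I}}e(hF(m))=\Big(\frac Mh\Big)^{1/2}\bigg(\sum_{n/h\in F'(\mathcal{I})}\phi''\Big(\frac nh\Big)^{1/2}e\Big(Mh\phi\Big(\frac nh\Big)-\frac18\Big)+O(1)\bigg).
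\end{equation*}
By partial summation in $n/h$ it follows that, for $1/2\leq H\leq M^{2/5}$,
\begin{equation}
\sum_h\beta(h/H)\sum_{m\in\mathcal{I}}e(hF(m))\lesssim(M/H)^{1/2}\big(\sup|S(H)|+H\big).\label{Bprocess}
\end{equation}

In this section we prove \eqref{near-bound} together with the following estimate.

\begin{proposition}\label{high}
If $H\leq M^{2/5}$ then $S(H)\lessapprox M^{1/6}H^{4/3}$.
\end{proposition}

This is trivial for $H\leq M^{1/4}$. So let $M^{1/4}<H\leq M^{2/5}$ and put
\begin{equation*}
\Delta=(MH)^{1/5},\qquad s=\Delta^{-2},\qquad L=H/\Delta\geq1.
\end{equation*}
Note that $MHs^2=\Delta$.

Let $X$ be the space of pairs $(\Lambda,\chi)$, where $\Lambda\subset\R^2$ is a lattice of covolume $L^{-2}$ and $\chi$ is a unitary character of $\Lambda$. We give it the $\mathrm{SL}_2(\R)$-invariant probability measure in $\Lambda$ and the Haar probability measure in $\chi$. Let $X_j$ be the part where $\Lambda$ has no nonzero vector shorter than $M^{-j}$. Put $q(\xi)=\xi_1^2/\xi_2$. For smooth $b$ with compact support in $\{\xi_2>0\}$ define
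\begin{equation*}
U[b](\Lambda,\chi)=\sum_{\xi\in\Lambda}b(\xi)\chi(\xi)e(\Delta q(\xi)).
\end{equation*}
Parseval's identity in $\chi$ and Siegel's mean value formula \cite{Siegel} give
\begin{equation}
\int_X|U[b]|^2=L^2\int_{\R^2}|b|^2.\label{siegel}
\end{equation}
For $g\in\mathrm{SL}_2(\R)$ and a linear form $z$, let $T_{g,z}(\Lambda,\chi)=(g\Lambda,\chi')$ with $\chi'(g\xi)=\chi(\xi)e(z(\xi))$. This map preserves the measure, and
\begin{equation}
U[b]\circ T_{g,z}=U[b'],\qquad b'(\xi)=b(g\xi)e\big(z(\xi)+\Delta q(g\xi)-\Delta q(\xi)\big).\label{action}
\end{equation}

Fix a large constant $C_0$. Divide $I_0=[-C_0,C_0]$ repeatedly into $B$ equal parts until we reach intervals $\omega$, called \emph{leaves}, with $r^2\leq\Delta|\omega|^2\leq r^3$. For an interval $I=[c,c+|I|]$ of this tree put
\begin{equation*}
\Delta_I=\Delta|I|^2,\qquad A_I\xi=\big((\xi_1-c\xi_2)/|I|,\ \xi_2\big).
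\end{equation*}
Let $N_0=\lceil10/\epsilon\rceil$. Let $\mathcal{A}_\omega(K)$ be the set of functions $\tilde b\circ A_\omega$, where $\tilde b$ is smooth, supported in $[-K,K]\times[1/K,K]$, and satisfies $|\partial^\alpha\tilde b|\leq Kr^{|\alpha|}$ for $|\alpha|\leq N_0$. Our weights are
\begin{equation*}
G_I^K=\sum_{\omega\subset I}\Big(M^{-1}+\sup_{b\in\mathcal{A}_\omega(K)}|U[b]|^2\Big).
\end{equation*}
Let $\varphi$ be a smooth function supported in $[-1,1]$ whose integer translates sum to $1$, and let $c_\omega$ be the midpoint of $\omega$. For $w\in r^{-1}\Z\cap[1/C_0,C_0]$ put
\begin{equation*}
b_{I,w}(\xi)=\varphi(r(\xi_2-w))\sum_{\omega\subset I}\varphi\Big(\frac{\xi_1/\xi_2-c_\omega}{|\omega|}\Big),\qquad b_0=\sum_wb_{I_0,w}.
\end{equation*}
Thus $b_0=1$ when $|\xi_1/\xi_2|\leq C_0/2$ and $2/C_0\leq\xi_2\leq C_0/2$.

\begin{lemma}\label{twelfth}
There is $K=O(1)$ such that $G=G_{I_0}^K$ satisfies
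\begin{equation*}
\int_{X_1}|U[b_0]|^{12}G^{-5}\lessapprox L^2.
\end{equation*}
\end{lemma}

\begin{proof}
There are $O(r)$ values of $w$, so we may fix one and replace $b_0$ by $b_{I_0,w}$. Write $U_I=U[b_{I,w}]$. Let $I$ be an interval of the tree that is not a leaf. We verify the hypotheses of Lemma \ref{step} with $k=3$ for $U_I=\sum_\tau U_\tau$, where $\tau$ runs over the children of $I$.

Write $\eta=A_I\xi$ and $t=\eta_1/\eta_2$. The function $\ell=\Delta q-\Delta_Iq\circ A_I$ is linear. For $|y|\leq2r$ let $T_y=T_{g,z}$, where
\begin{gather*}
g=A_I^{-1}\begin{pmatrix}\mathrm{e}^u&0\\v&\mathrm{e}^{-u}\end{pmatrix}A_I,\qquad u=\frac{y_2}{3w\Delta_I},\qquad v=-\frac{y_3}{w\Delta_I},\\
z(\xi)=y_1\eta_1/w+\ell(\xi)-\ell(g\xi).
\end{gather*}
Since $\|g^{\pm1}\|\leq M$, both $T_y$ and its inverse map $X_j$ into $X_{j+1}$. The phase in \eqref{action} is
\begin{equation}
\frac{y_1\eta_1}{w}+\Delta_I\eta_2t^2\Big(\frac{\mathrm{e}^{3u}}{1+\mathrm{e}^uvt}-1\Big)=\frac{\eta_2}{w}\,y\cdot\gamma_3(t)+\Delta_I\eta_2E(u,v,t),\label{cubic}
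\end{equation}
where $E$ is smooth and vanishes to second order at $u=v=0$.

Recall that $\Delta_I\geq B^2r^2$. If $b_{\tau,w}(g\xi)\neq0$ for some $y$, then $\eta_2=w+O(1/r)$, and $t\in3\tau$ after $I$ is rescaled to $[0,1]$. For such $\xi$ the function
\begin{equation*}
y\mapsto b_{\tau,w}(g\xi)\,e\big((\eta_2/w-1)y\cdot\gamma_3(t)+\Delta_I\eta_2E(u,v,t)\big)
\end{equation*}
has derivatives $O_\alpha(r^{-|\alpha|})$. For the exponential this follows from $\Delta_I\geq r^2$. For the first factor, each derivative costs $O((|I|/|\omega|+r)/\Delta_I)=O(1/r)$. On $X_j$ there are at most $M^{O(j)}$ such $\xi$. This proves hypothesis (1).

Now let $\omega\subset I$ be a leaf. Then
\begin{equation*}
A_\omega gA_\omega^{-1}=\mathrm{Id}+O\Big(\frac{r|I|}{|\omega|\Delta_I}\Big)=\mathrm{Id}+O(1/r).
\end{equation*}
On the supports in question, all derivatives of \eqref{cubic} with respect to $\eta$ are $O(r)$. The same is therefore true with respect to $A_\omega\xi$. By the Leibniz rule, the map $b\mapsto b'$ of \eqref{action} and its inverse send $\mathcal{A}_\omega(K)$ into $\mathcal{A}_\omega(K')$, where $K'$ depends only on $K$ and $\epsilon$. Applying this twice we get
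\begin{equation*}
\sum_\tau\sup_yG_\tau^K(T_yx)\leq G_I^{K'}(x)\leq\inf_yG_I^{K''}(T_yx),
\end{equation*}
which is hypothesis (2).

Choose $K_0$ with $b_{\omega,w}\in\mathcal{A}_\omega(K_0)$ for all leaves, and replace $K$ by $K''$ at each of the $O(1/\epsilon)$ levels going up the tree. Iterating Lemma \ref{step} and using \eqref{siegel}, we obtain
\begin{equation*}
\int_{X_1}|U_{I_0}|^{12}G^{-5}\lessapprox1+\sum_\omega\int_X|U_\omega|^{12}\big(G_\omega^{K_0}\big)^{-5}\leq1+\sum_\omega\int_X|U_\omega|^2\lesssim L^2.\qedhere
\end{equation*}
\end{proof}

We now place the arcs of our curve in $X$. Let $\mathcal{T}$ be the set of $t\in s\Z$ with $[t-s,t+s]\subset J$, so that $\#\mathcal{T}\lesssim\Delta^2$. Since $sH\leq1$,
\begin{equation*}
S(H)=\sum_{t\in\mathcal{T}}S_t+O(H),\qquad S_t=\sum_{n,h}\beta\Big(\frac hH\Big)\varphi\Big(\frac{n/h-t}{s}\Big)e\big(Mh\phi(n/h)\big).
\end{equation*}
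Put
\begin{equation*}
\lambda_t=\Big(\frac2{\phi''(t)}\Big)^{1/3},\qquad g_t(n,h)=\Big(\frac{n-th}{\lambda_tsH},\frac{\lambda_th}{H}\Big),\qquad\Lambda_t=g_t\Z^2.
\end{equation*}
The lattice $\Lambda_t$ has covolume $L^{-2}$, and its nonzero vectors have length $\gtrsim1/H$. Let $\Omega$ be the set of matrices
\begin{equation*}
\begin{pmatrix}1&c\\0&1\end{pmatrix}\begin{pmatrix}\mathrm{e}^u&0\\v&\mathrm{e}^{-u}\end{pmatrix},\qquad|c|\leq1,\quad|u|,|v|\leq\Delta^{-1}.
\end{equation*}
Its Haar measure is $\asymp\Delta^{-2}$.

By Taylor's formula and $MHs^3\leq1$, the difference $Mh\phi(n/h)-\Delta q(g_t(n,h))$ is a linear function plus a function of $g_t(n,h)$ with bounded derivatives. For $g\in\Omega$, the difference $\Delta q\circ g-\Delta q$ is also linear up to a function with bounded derivatives, because a shear changes $q$ by a linear function. Hence there is a character $\chi_{t,g}$ of $g\Lambda_t$ such that
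\begin{equation}
\chi_{t,g}(\xi)e(\Delta q(\xi))=e\big(Mh\phi(n/h)+E_{t,g}(\xi)\big),\qquad\xi=gg_t(n,h),\label{match}
\end{equation}
where $E_{t,g}$ has bounded derivatives on each fixed compact subset of $\{\xi_2>0\}$. For $z\in\R^2$ let $x_{t,g,z}\in X_1$ be the lattice $g\Lambda_t$ with the character $\chi_{t,g}(\xi)e(z\cdot\xi)$. Put
\begin{equation*}
G_t=\sup_{g\in\Omega,\ |z|\leq r}G(x_{t,g,z}).
\end{equation*}

The following lemma is a form of the second spacing estimate of Iwaniec and Mozzochi \cite{IM}. It is proved in Appendix \ref{appA}.

\begin{lemma}\label{coincidence}
There are $O(\Delta^2)$ triples $(t,t',\gamma)\in\mathcal{T}^2\times\mathrm{SL}_2(\Z)$ with $g_{t'}\gamma g_t^{-1}\in\Omega^{-1}\Omega$.
\end{lemma}

\begin{lemma}\label{arcs}
$S(H)\lessapprox H+H^{1/3}(MH)^{1/6}\big(\sum_tG_t\big)^{5/12}$.
\end{lemma}

\begin{proof}
By \eqref{match}, $S_t=U[b](x_{t,g,0})$ for each $g\in\Omega$, with $b$ in a bounded set of smooth functions. If $C_0$ is large then $b_0=1$ on the support of $b$. We write $b=bb_0$ and apply Fourier inversion to $b$. Up to a negligible error this gives
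\begin{equation}
|S_t|\lesssim\int_{|z|\leq r}|U[b_0](x_{t,g,z})|\dd z.\label{localconst}
\end{equation}
Let $\Psi(\Lambda)$ be the mean over $\chi$ of $|U[b_0]|^{12}G^{-5}\mathbf{1}_{X_1}$, and put $\Pi_t=\int_\Omega\Psi(g\Lambda_t)\dd g$.

The characters of $g\Lambda_t$ form the torus $\R^2/(g\Lambda_t)^*$, of area $L^2$. The dual lattice $(g\Lambda_t)^*$ is a rotation of $L^2g\Lambda_t$. So the disk $|z|\leq r$ covers this torus at most
\begin{equation*}
\nu_t=\#\{\xi\in\Lambda_t:|\xi|\leq CrL^{-2}\}
\end{equation*}
times. Averaging \eqref{localconst} over $\Omega$ and using H\"older's inequality, we get
\begin{equation}
|S_t|\lessapprox G_t^{5/12}\big(\nu_tL^2\Delta^2\Pi_t\big)^{1/12}\label{onearc}
\end{equation}
with a negligible error.

A nonzero vector counted by $\nu_t$ has $|h|\leq Y$ and $|n-th|\leq sY$, where $Y\asymp r\Delta^2/H\leq r\Delta$. Since $sY\asymp r/H$ is small, $h\neq0$. Lemma \ref{farey} gives $\sum_t\nu_t\lessapprox\Delta^2$.

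By unfolding, $\Pi_t$ is a constant multiple of $\int\Psi\chi_t$, where $\chi_t(\Lambda)$ is the number of $g\in\Omega$ with $g\Lambda_t=\Lambda$. If $g\Lambda_t=g'\Lambda_{t'}$, then $g_{t'}\gamma g_t^{-1}=g'^{-1}g$ for some $\gamma\in\mathrm{SL}_2(\Z)$, and $g'$ is determined by $t,g,t',\gamma$. So Lemma \ref{sieve} applies, with $m_t$ the number of triples in Lemma \ref{coincidence} whose first entry is $t$. Together with Lemma \ref{twelfth} it gives
\begin{equation*}
\sum_t\Pi_t^{1/2}\lessapprox\Delta L=H.
\end{equation*}
Summing \eqref{onearc} by H\"older's inequality, we find that
\begin{align*}
\sum_t|S_t|&\lessapprox H^{1/6}\Big(\sum_tG_t\Big)^{5/12}\Big(\sum_t\nu_t^{1/5}\Big)^{5/12}\Big(\sum_t\Pi_t^{1/2}\Big)^{1/6}\\
&\lessapprox H^{1/3}\Delta^{5/6}\Big(\sum_tG_t\Big)^{5/12}.\qedhere
\end{align*}
\end{proof}

The weights are in turn controlled by lattice points near the original curve. Let $Z(\delta)$ be the largest number of integers $m$ with $\|F(m)\|\leq\delta$ in an interval of length $M$.

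\begin{lemma}\label{weights}
$\sum_tG_t\lessapprox H^2+H^3M^{-1}Z(Cr^8/H)$.
\end{lemma}

\begin{proof}
For each $t$ choose any $g\in\Omega$ and $|z|\leq r$. Then for each leaf $\omega$ choose any $b\in\mathcal{A}_\omega(K)$. The terms $M^{-1}$ in $G$ contribute $O(1)$ in total, so it suffices to bound the sum of $|U[b](x_{t,g,z})|^2$ over $t$ and $\omega$.

Put $s'=s|\omega|$, so that $r^2\leq MHs'^2\leq r^3$. Define $t'$ by the condition that $gg_t$ maps the ray $n=t'h$ to the ray $\xi_1=c_\omega\xi_2$. For fixed $t$ these numbers lie within $O(s)$ of $t$ and are $\gtrsim s'$ apart. Hence each interval of length $s'$ contains $O(1)$ of all the $t'$. By \eqref{match} and Taylor's formula at $t'$, the sum $U[b](x_{t,g,z})$ equals
\begin{equation*}
\Sigma(t')=\sum_{n,h}\tilde b\Big(\frac{n-t'h}{s'H},\frac hH\Big)e\big(M\phi(t')h+M\phi'(t')(n-t'h)\big),
\end{equation*}
where $\tilde b$ is supported in a fixed compact subset of the upper half plane and $\partial^\alpha\tilde b=O(r^{3|\alpha|})$ for $|\alpha|\leq N_0$.

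If $H\leq M^{1/3}$, we bound $\Sigma(t')$ by the number of its terms. Since $s'H^2\lessapprox1$, Lemma \ref{farey} with $Y\asymp H$ gives $\sum|\Sigma(t')|^2\lessapprox H^2$.

Let $H>M^{1/3}$ and write $x=x(t')$. By Poisson summation,
\begin{equation*}
\Sigma(t')=s'H^2\sum_{m,k\in\Z}\widehat{\tilde b}\Big(s'H(x-m),\ H\big(k-F(x)-t'(m-x)\big)\Big).
\end{equation*}
Since $\widehat{\tilde b}(\zeta)\lesssim(1+|\zeta|/r^3)^{-N_0}$, we get $\Sigma(t')\lesssim s'H^2n'(t')+M^{-10}$, where $n'(t')$ counts the points $(m,k)\in\Z^2$ with
\begin{equation*}
|m-x|\leq\frac{r^4}{s'H},\qquad|k-F(x)-t'(m-x)|\leq\frac{r^4}H.
\end{equation*}
Every such point satisfies $|k-F(m)|\lesssim r^8/H$ and $m=O(M)$, and it is counted for $O(r^4)$ of the $t'$. Thus $\sum n'(t')\lessapprox Z(Cr^8/H)$.

Taking differences of these points shows that $n'(t')\leq1+n(t')$, where $n(t')$ is the quantity in Lemma \ref{farey} with spacing $s'$ and $Y=2r^4/(s'H)$. Hence $n'(t')^2\leq n'(t')+4n(t')^2$. Here $Y^2\lessapprox M/H$ and $s'Y^2\lessapprox1$, so $\sum n(t')^2\lessapprox M/H$. The lemma follows because $(s'H^2)^2\lessapprox H^3/M$.
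\end{proof}

\begin{proof}[Proof of Proposition \ref{high} and of \eqref{near-bound}]
Fix the constants in \eqref{admissible}. Let $\kappa$ be the infimum of all $\kappa'\geq0$ such that $Z(\delta)\lesssim\delta M^{1+\kappa'}$ uniformly in $M$, $F$ and $\delta\geq M^{-2/5}$. Trivially $\kappa\leq2/5$. Lemmas \ref{arcs} and \ref{weights} give
\begin{equation}
S(H)\lessapprox M^{1/6+5\kappa/12}H^{4/3}\qquad(H\leq M^{2/5}).\label{boot}
\end{equation}
Let $\varrho\geq0$ be a Schwartz function with $\varrho\geq1$ on $[-1,1]$ and $\widehat\varrho$ supported in $[-1,1]$. For every real $y$,
\begin{equation}
\#\{k\in\Z:|k-y|\leq\delta\}\leq\delta\sum_{|h|\leq1/\delta}\widehat\varrho(\delta h)e(hy).\label{majorant}
\end{equation}
Take $y=F(m)$, sum over $m$, and split the sum over $h$ smoothly into blocks $|h|\in[H,2H]$. For $M^{-2/5}\leq\delta\leq1$, the bounds \eqref{Bprocess} and \eqref{boot} give
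\begin{equation*}
Z(\delta)\lessapprox\delta M+\delta\max_{H\leq M^{2/5}}M^{2/3+5\kappa/12}H^{5/6}\lesssim\delta M^{1+5\kappa/12}.
\end{equation*}
As $\epsilon$ is arbitrary, $\kappa\leq5\kappa/12$, and so $\kappa=0$. This proves the proposition, and it proves \eqref{near-bound} for $\delta\geq M^{-2/5}$. Smaller $\delta$ follow by monotonicity.
\end{proof}

\section{Exponential sums of intermediate frequency}\label{sec4}

In this section $M^{1/5}<H\leq M^{2/5}$. By a \emph{model phase of order $\sigma$} we mean a function
\begin{equation*}
f(m,n)=T\Phi(m/H,n/H)+\textrm{an affine function},\qquad|T|\asymp H^\sigma,
\end{equation*}
where $\Phi$ has bounded derivatives on $[1/2,5]\times[1/2,3]$ and is sufficiently close there, in the $C^{20}$ norm, to $x^2y^{-b}$ with $b=1$ or $b=2$. Let $\mathcal{Q}=\Z^2\cap([H,4H]\times[H,2H])$. For integers $1\leq N\leq H^{1/2}$ define $A(N)\geq0$ by
\begin{equation*}
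A(N)^2=\sup_{\alpha\in\R}\frac1{H^2}\sum_{(m,n)\in\mathcal{Q}}\Big|\frac1N\sum_{u=1}^Ne\big(f(m,n+u)+\alpha u\big)\Big|^2.
\end{equation*}
Averaging over $\alpha$ shows that $A(N)^2\gtrsim1/N\geq N/H$. If $\mathcal{Q}'\subset\mathcal{Q}$ meets each vertical line in an interval of integers, then shifting $n$ gives
\begin{equation}
\sum_{\mathcal{Q}'}e(f)\lesssim H^2A(N)+HN\lesssim H^2A(N).\label{shift}
\end{equation}
We also use the standard completion inequality
\begin{equation}
\max_{N'\leq N}\Big|\sum_{u=1}^{N'}a_u\Big|\leq\int_0^1\min\{N,\|\alpha\|^{-1}\}\Big|\sum_{u=1}^Na_ue(\alpha u)\Big|\dd\alpha.\label{completion}
\end{equation}

Suppose that $k\leq\sigma<k+1$ with $k\in\{3,4,5\}$, and put $\rho=k+1-\sigma$. Let $N_k=1$. For $j>k$ let $N_j$ be the largest power of $B$ not exceeding $H^{(j-\sigma)/j}$. This is the length at which the Taylor term of degree $j$ begins to matter. Write $x_j(\xi)=\partial_n^jf(\xi)/j!$ and fix a small constant $c_1>0$. For $k\leq l\leq\min\{k+2,6\}$ let $\mathcal{P}_l$ be the number of pairs $\xi,\xi'\in\mathcal{Q}$ with $|\xi-\xi'|\leq c_1H$ and
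\begin{equation*}
\|x_k(\xi)-x_k(\xi')\|\leq2N_{l+1}^{-k},\qquad|x_j(\xi)-x_j(\xi')|\leq2N_{l+1}^{-j}\quad(k<j\leq l).
\end{equation*}
Note that $N_{l+1}\leq H^{1/2}$.

\begin{lemma}\label{recursion}
For these $l$,
\begin{equation*}
A(N_{l+1})^{p_l}\lessapprox H^{-4}\mathcal{P}_l\prod_{j=k+1}^lA(N_j)^{2j}.
\end{equation*}
\end{lemma}

\begin{proof}
Put $N=N_{l+1}$. For $x\in(\R/\Z)^k\times\R^{l-k}$ let $P_x(u)=\sum_{j=1}^lx_ju^j$. Let $X_{K'}$ now denote the set where $|x_j|\leq K'rN_j^{-j}$ for $k<j\leq l$. Divide $(0,N]$ repeatedly into $B$ equal parts, down to length $1$. For an interval $I$ of this tree put
\begin{equation*}
U_I(x)=\sum_{u\in I}e(P_x(u)),\qquad W_I^K(x)=\frac1M+\frac1{|I|}\sup_Y\Big|\sum_{u\in I}e(P_x(u)+Y(u))\Big|,
\end{equation*}
where the supremum is over real functions with $|Y'|\leq Kr/|I|$ on $I$. For $k\leq j\leq l$ and $N_j\leq|I|\leq N_{j+1}$ define
\begin{gather*}
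\Gamma_{I,j}^K=\prod_{i=k+1}^j\bigg(\frac{N_i}{|I|}\sum_{\omega\subset I,\ |\omega|=N_i}(W_\omega^K)^2\bigg)^i,\\
E_{I,j}(K,K')=|I|^{p_j/2}\int_{X_{K'}}\Big(\frac{|U_I|}{|I|}\Big)^{p_j}\frac{\dd x}{\Gamma_{I,j}^K}.
\end{gather*}

Let $I=(c,c+|I|]$ with $N_j<|I|\leq N_{j+1}$. For $y\in\R^j$ with $|y|\leq2r$, let $T_y$ be the translation that adds to $P_x$ the polynomial $y\cdot\gamma_j((u-c)/|I|)$, less its constant term. For $k<i\leq j$ it changes $x_i$ by
\begin{equation*}
O\Big(r\sum_{i'=i}^jN^{i'-i}N_{i'}^{-i'}\Big)=O\big(rN_i^{-i}\big).
\end{equation*}
Hence $T_y^{\pm1}X_{K'}\subset X_{K'+C}$. Also $W_\omega^K\circ T_y^{\pm1}\leq W_\omega^{K+C}$ for $\omega\subset I$.

Hypothesis (1) of Lemma \ref{step} holds in dimension $j$ with constant coefficients. Put $q=p_j/2-1$. Since $\sum_{i=k+1}^ji\leq q$, H\"older's inequality gives hypothesis (2) for
\begin{equation*}
G_\tau=|\tau|\big(\Gamma_{\tau,j}^K\big)^{1/q},\qquad G=|I|\big(\Gamma_{I,j}^{K+2C}\big)^{1/q}.
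\end{equation*}
Therefore, up to a negligible error,
\begin{equation*}
E_{I,j}(K+2C,K')\lesssim B^\epsilon\max_\tau E_{\tau,j}(K,K'+2C).
\end{equation*}
If $|I|=N_j$ with $j>k$, then $\Gamma_{I,j}^K=\Gamma_{I,j-1}^K(W_I^K)^{2j}$. As $p_j-p_{j-1}=2j$, this gives $E_{I,j}\leq N_j^jE_{I,j-1}$. If $|I|=1$, then $E_{I,k}=|X_{K'}|\lessapprox\prod_{j=k+1}^lN_j^{-j}$. Combining these facts, for each fixed $K'$ we find $K=O(1)$ such that
\begin{equation}
\int\Psi\lessapprox N^{-p_l/2},\qquad\Psi=\Big(\frac{|U_{(0,N]}|}{N}\Big)^{p_l}\frac{\mathbf{1}_{X_{K'}}}{\Gamma_{(0,N],l}^K}.\label{weylmean}
\end{equation}

For $\xi=(m,n)\in\mathcal{Q}$ let $\mathcal{C}_\xi$ be the box $|x_j-x_j(\xi)|\leq N^{-j}$, $1\leq j\leq l$. It lies in $X_{K'}$ for a suitable $K'$, and its measure is $\asymp N^{-p_l/2}$. For $x\in\mathcal{C}_\xi$ the function $f(m,n+u)-P_x(u)$ has derivative $O(1/N)$ on $[0,N]$.

Let $a_\xi$ be the mean of $|U_{(0,N]}|/N$ over $\mathcal{C}_\xi$. By partial summation, \eqref{completion} and Minkowski's inequality,
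\begin{equation*}
A(N)^2\lessapprox\sup H^{-2}\sum_\xi a_\xi^2,
\end{equation*}
where the supremum is over the phases $f(m,n)+\alpha n$. These all have the same $A(\cdot)$ and the same $\mathcal{P}_l$, so we may take $\alpha=0$.

Let $V_i(\xi)$ be the supremum over $\mathcal{C}_\xi$ of the $i$th bracket in $\Gamma_{(0,N],l}^K$. By partial summation, on $\mathcal{C}_\xi$ the sum in $W_\omega^K$ is at most $O(r)$ times the largest partial sum of $e(f(m,n+u))$ over $\omega$. So \eqref{completion} gives
\begin{equation*}
H^{-2}\sum_\xi V_i(\xi)\lessapprox A(N_i)^2+N/H\lesssim A(N_i)^2.
\end{equation*}
Let $\Pi_\xi$ be the mean of $\Psi$ over $\mathcal{C}_\xi$. Split $\mathcal{Q}$ into $O(1)$ squares of diameter at most $c_1H$, and in each square apply Lemma \ref{sieve} to the indicator functions of the $\mathcal{C}_\xi$. By \eqref{weylmean} we get $\sum_\xi\Pi_\xi^{1/2}\lessapprox\mathcal{P}_l^{1/2}$.

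Finally $a_\xi^2\leq\Pi_\xi^{2/p_l}\prod_iV_i(\xi)^{2i/p_l}$. Since $4+\sum_{i=k+1}^l2i\leq p_l$, H\"older's inequality gives
\begin{equation*}
H^{-2}\sum_\xi a_\xi^2\lessapprox\big(H^{-2}\mathcal{P}_l^{1/2}\big)^{4/p_l}\prod_{i=k+1}^lA(N_i)^{4i/p_l}.\qedhere
\end{equation*}
\end{proof}

The pair counts are estimated in Appendix \ref{appB}.

\begin{lemma}\label{pairs}
We have $\mathcal{P}_k\lesssim H^4N_{k+1}^{-k}$. If $k\in\{3,4\}$ and $\rho\leq1/2$, then
\begin{equation*}
\mathcal{P}_{k+1}\lessapprox H^{2-\rho}N_{k+2}\big(H^{1/2}+N_{k+2}^2\big),\qquad\mathcal{P}_{k+2}\lessapprox H^2\big(1+N_{k+3}H^{-\rho}\big).
\end{equation*}
\end{lemma}

\begin{proposition}\label{middle}
Define $\sigma$ by $H^\sigma=MH$. If $9/2\leq\sigma<6$ then $S(H)\lessapprox H^{2-c(\sigma)}$, where
\begin{align*}
c(5-\rho)&=\frac1{42}\Big(\min\Big\{2,\frac{12+6\rho}7\Big\}+\frac{8+26\rho}{15}\Big)&&(0<\rho\leq1/2),\\
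c(6-\rho)&=\frac{\rho}{36}&&(0<\rho\leq1).
\end{align*}
\end{proposition}

\begin{proof}
Fix a large integer $q$. Split $J$ into $O(1)$ intervals, each contained in some $[(a+1)/q,(a+2)/q]$ with $a\in\Z$, and put $m=qn-ah$. Then $(m,h)\in\mathcal{Q}$. By Taylor's formula at $a/q$, the phase $Mh\phi(n/h)$ is a linear function of $(m,h)$ plus $T\Phi(m/H,h/H)$, where
\begin{equation*}
T=\frac{MH\phi''(a/q)}{2q^2},\qquad\Phi(x,y)=\frac{x^2}y+O(1/q).
\end{equation*}
The last relation holds in each fixed $C^j$ norm on compact subsets of $\{y>0\}$. We detect the congruence $m\equiv-ah\pmod q$ by additive characters, which only adds linear terms, and we remove $\beta$ by partial summation. It remains to bound the left side of \eqref{shift} for the resulting model phase $f$ of order $\sigma$.

Below, $a_j$ denotes a number for which $A(N_j)\lessapprox H^{-a_j}$. If $\sigma=6-\rho$, then Lemmas \ref{recursion} and \ref{pairs} with $k=l=5$ allow $30a_6=5\rho/6$, as required.

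As a preparation for the other case, consider any model phase of order $4-\rho$ with $0<\rho\leq1/2$. Here $k=3$, and Lemma \ref{pairs} gives $\mathcal{P}_4\lessapprox H^{3-\rho}$. Taking $l=3,4,5$ in turn, we may choose
\begin{gather*}
12a_4=\frac{3\rho}4,\qquad20a_5=1+\rho+8a_4,\\
30a_6=\min\Big\{2,\frac{10+5\rho}6\Big\}+8a_4+10a_5=\min\Big\{2,\frac{10+5\rho}6\Big\}+\frac12+\frac{5\rho}4.
\end{gather*}
Hence $a_6\geq\min\{\rho/4,1/10\}$. By \eqref{shift}, the sum of such a phase over $\mathcal{Q}$ is
\begin{equation}
\lessapprox H^{2-\min\{\rho/4,\,1/10\}}.\label{order4}
\end{equation}

Now let $\sigma=5-\rho$ with $0<\rho\leq1/2$, so that $k=4$. Expanding the square gives
\begin{equation*}
A(N_5)^2\lesssim\frac1{N_5}+\max_{1\leq u<N_5}\frac1{H^2}\Big|\sum_{(m,n)\in\mathcal{Q}}e\big(f(m,n+u)-f(m,n)\big)\Big|.
\end{equation*}
Since $u\leq H^{\rho/5}$, the differenced phase is a model phase with $b=2$, of order $4-\rho'$ with $4\rho/5\leq\rho'\leq\rho$. As $\min\{\rho'/4,1/10\}\geq\rho/5$, the bound \eqref{order4} allows $a_5=\rho/10$.

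We have $N_6^2\leq H^{1/2}$, so Lemma \ref{pairs} gives $H^{-4}\mathcal{P}_5\lessapprox H^{-4/3-5\rho/6}$. Taking $l=5,6$ in Lemma \ref{recursion}, we may choose
\begin{equation*}
30a_6=\frac43+\frac{5\rho}6+10a_5,\qquad42a_7=\min\Big\{2,\frac{12+6\rho}7\Big\}+10a_5+12a_6.
\end{equation*}
Thus $a_7=c(5-\rho)$, and \eqref{shift} finishes the proof.
\end{proof}

\begin{proof}[Proof of \eqref{psi-bound}]
Put $\delta=M^{\theta-1}$. Let $\psi_\delta$ be the convolution of $\psi$ with a smooth even probability density, rescaled to have support in $[-\delta,\delta]$. Since $\psi(x)-x$ is nonincreasing,
\begin{equation*}
\psi_\delta(x+\delta)-\delta\leq\psi(x)\leq\psi_\delta(x-\delta)+\delta.
\end{equation*}
Expand $\psi_\delta$ in a Fourier series. The modes $|h|\geq M^{2/5}$ are negligible. We split the others smoothly into $O(\log M)$ blocks $|h|\in[H,2H]$ and apply \eqref{Bprocess} to $F\pm\delta$. It then suffices to show that
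\begin{equation}
M^{1/2}H^{-3/2}S(H)\lessapprox M^\theta\qquad(H\leq M^{2/5}).\label{block}
\end{equation}

For $H\leq M^{1/5}$ the trivial bound gives $M^{3/5}$. For $H\geq M^{79/278}$, Proposition \ref{high} gives $M^{2/3}H^{-1/6}\leq M^\theta$.

In the remaining range $5-38/79<\sigma<6$. By Proposition \ref{middle} we need
\begin{equation*}
c(\sigma)\geq c_*(\sigma):=\sigma/2-\theta(\sigma-1).
\end{equation*}
The function $c_*$ is linear, with
\begin{equation*}
c_*\Big(5-\frac{38}{79}\Big)=\frac{19}{237},\qquad c_*(5)=\frac{19}{834},\qquad c_*(6)<0.
\end{equation*}
On $[5-38/79,5)$ the function $c$ is concave. It equals $19/237$ at the left endpoint and tends to $118/2205>19/834$ at the right endpoint. On $[5,6)$ it is linear and positive, with $c(5)=1/36>19/834$. This proves \eqref{block}.
\end{proof}

\section{Spectrum counting to lattice counting}\label{sec5}

We collect here the results that we need from \cite{Guo}. By scaling we take $\mathscr{B}$ to be the unit ball, and in this section $d\geq3$. Let
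\begin{equation*}
g(t)=\big(\sqrt{1-t^2}-t\arccos t\big)/\pi\qquad(0\leq t\leq1),
\end{equation*}
and let $\mathcal{D}$ be the region between the graph of $g$ and the coordinate axes. Let $j_{\nu,k}$ be the $k$th positive zero of $J_\nu$. For integers $l\geq0$ put
\begin{align*}
\mathscr{N}_l(\mu)&=\#\{(n,k)\in\Z^2:n\geq l,\ k\geq1,\ j_{n+d/2-1,k}\leq\mu\},\\
\mathcal{N}_l(\mu)&=\#\{(n,k)\in\Z^2:n\geq l,\ k\geq1,\ (n+\tfrac d2-1,k-\tfrac14)\in\mu\mathcal{D}\}.
\end{align*}
Both vanish for $l\geq\mu-d/2+1$. Let $m_l$ be the dimension of the space of spherical harmonics of degree $l$, with $m_{-1}=0$. Separation of variables gives
\begin{equation}
\mathscr{N}_\mathscr{B}(\mu)=\sum_{l\geq0}(m_l-m_{l-1})\mathscr{N}_l(\mu),\qquad0\leq m_l-m_{l-1}\lesssim(l+1)^{d-3}.\label{separation}
\end{equation}
For $0\leq l<\mu-d/2+1$ and $0<k-1/4\leq\mu/\pi$ define
\begin{gather*}
V_l(\mu)=\vol\Big(\mu\mathcal{D}\cap\Big\{x\geq l+\frac{d-3}2\Big\}\Big)-\frac14\Big(\mu-l-\frac{d-3}2\Big),\\
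F_\mu(k)=\mu\,g^{-1}\Big(\frac{k-1/4}\mu\Big)-\frac d2+1.
\end{gather*}

\begin{lemma}[Guo \cite{Guo}]\label{guo}
There is $C>0$ such that, uniformly in $l$,
\begin{equation}
|\mathscr{N}_l(\mu)-\mathcal{N}_l(\mu)|\leq\mathcal{N}_l(\mu+C\mu^{-3/7})-\mathcal{N}_l(\mu-C\mu^{-3/7})+O(\mu^{4/7}).\label{guo1}
\end{equation}
For $0\leq l<\mu-d/2+1$,
\begin{equation}
\mathcal{N}_l(\mu)=V_l(\mu)-\sum_{0<k-\frac14\leq\mu g\left(\frac{l+d/2-1}\mu\right)}\psi(F_\mu(k))+O(\mu^{1/3}).\label{guo2}
\end{equation}
Summing over these $l$, we have
\begin{equation}
\sum_l(m_l-m_{l-1})V_l(\mu)=\frac{\mu^d}{2^d\Gamma(d/2+1)^2}-\frac{\mu^{d-1}}{2(d-1)!}+O(\mu^{d-2}).\label{guo3}
\end{equation}
\end{lemma}

These statements are, respectively, Lemma 3.1, the decomposition in Appendix B, and the first two steps of the proof of Theorem 4.3 in \cite{Guo}. The main terms in \eqref{guo3} are the two Weyl terms of the unit ball.

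\section{Proof of the main theorems}\label{sec6}

The function $F_\mu$ is not admissible near the cusp of $\mathcal{D}$. We deal with this by cutting the curve at the points where its slope is an integer.

\begin{lemma}\label{cusp}
Let $d\geq3$ and $0\leq\delta\leq1$. Uniformly in $0\leq l<\mu-d/2+1$ we have $\mathcal{N}_l(\mu)=V_l(\mu)+O(\mu^{\theta+\epsilon})$. Uniformly in all $l\geq0$,
\begin{equation*}
\mathcal{N}_l(\mu+\delta)-\mathcal{N}_l(\mu)\lesssim\delta\mu^{1+\epsilon}+\mu^{3/5+\epsilon}.
\end{equation*}
\end{lemma}

\begin{proof}
Parametrize the graph of $g$ by $t=\cos a$ and $y=(\sin a-a\cos a)/\pi$, where $0<a\leq\pi/2$. This continues $g^{-1}$ analytically to $a\leq2\pi/3$. Put $v=\pi/a$. From $\mathrm{d}y/\mathrm{d}a=a\sin a/\pi$ we get
\begin{equation*}
y\asymp v^{-3},\quad(g^{-1})'(y)=-v,\quad(g^{-1})''(y)\asymp v^4,\quad(g^{-1})^{(i)}(y)=O_i(v^{3i-2}).
\end{equation*}

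For an integer $2\leq j\leq\mu^{1/4}$, the $k$ with $j\leq v<j+1$ lie in an interval of length $\asymp M_j:=\mu j^{-4}$. On the larger interval where $j-1/2\leq v\leq j+2$, we have
\begin{equation*}
F_\mu''\asymp M_j^{-1},\qquad F_\mu^{(i)}\lesssim j^{3i-2}\mu^{1-i}\leq M_j^{1-i}\quad(i\geq2).
\end{equation*}
So Theorem \ref{lattice-thm} applies to each piece at scale $M_j$, with constants independent of $j$. Only $O(\mu^{1/4})$ values of $k$ are left over. Since $\sum_jj^{-4\theta}<\infty$, the first assertion follows from \eqref{psi-bound} and \eqref{guo2}.

For the second assertion, note that $\partial_\mu F_\mu(k)=g^{-1}(y)+yv=O(1)$. Apart from $O(1)$ points with $k-1/4>\mu/\pi$, each point counted by $\mathcal{N}_l(\mu+\delta)-\mathcal{N}_l(\mu)$ therefore satisfies $|n-F_\mu(k)|\lesssim\delta$. We apply \eqref{near-bound} to each piece and use $\sum_jj^{-12/5}<\infty$.
\end{proof}

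\begin{proof}[Proof of Theorems \ref{ball-thm} and \ref{window-thm}]
Let $d\geq3$. By \eqref{guo1} and Lemma \ref{cusp},
\begin{equation*}
\mathscr{N}_l(\mu)=\mathcal{N}_l(\mu)+O(\mu^{3/5+\epsilon}).
\end{equation*}
Hence both assertions of Lemma \ref{cusp} hold with $\mathscr{N}_l$ in place of $\mathcal{N}_l$. We insert them in \eqref{separation}, where the coefficients with $l\leq\mu+1$ add up to $O(\mu^{d-2})$. The first assertion and \eqref{guo3} give Theorem \ref{ball-thm}. The second gives Theorem \ref{window-thm}.

For the disk, take $\mathscr{N}_0$ and $V_0$ as defined for $d=4$. Then $\mathscr{N}_0(\mu)$ counts the zeros $j_{\nu,k}\leq\mu$ with integer $\nu\geq1$, and $J_0$ has $\mu/\pi+O(1)$ zeros in $(0,\mu]$. So
\begin{equation*}
\mathscr{N}_\mathscr{B}(\mu)=2\mathscr{N}_0(\mu)+\frac\mu\pi+O(1),\qquad V_0(\mu)=\frac{\mu^2}8-\frac\mu{2\pi}-\frac\mu4+O(1).
\end{equation*}
This gives $\mathscr{N}_\mathscr{B}(\mu)=\mu^2/4-\mu/2+O(\mu^{\theta+\epsilon})$, as well as the bound in short windows.
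\end{proof}

\appendix

\section{Proof of Lemma \ref{coincidence}}\label{appA}

A matrix in $\Omega^{-1}\Omega$ has diagonal entries $1+O(1/\Delta)$, lower left entry $O(1/\Delta)$ and upper right entry $O(1)$. Write $\gamma=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)$, $\lambda=\lambda_t$ and $\lambda'=\lambda_{t'}$. Then
\begin{equation*}
g_{t'}\gamma g_t^{-1}=\begin{pmatrix}(a-ct')\lambda/\lambda'&\big(at+b-t'(ct+d)\big)/(\lambda\lambda's)\\c\lambda\lambda's&(ct+d)\lambda'/\lambda\end{pmatrix}.
\end{equation*}
Thus $c=O(\Delta)$, $a=O(1+|c|)$, $d=O(1+|c|)$, and
\begin{equation}
ct+d=\frac{\lambda}{\lambda'}+O(\Delta^{-1})\asymp1,\qquad t'=\frac{at+b}{ct+d}+O(s).\label{magic}
\end{equation}
In particular $\gamma$ and $t$ leave $O(1)$ choices for $t'$. For any fixed $C_1$, there are $O(1)$ matrices with $|c|\leq C_1$, and they contribute $O(\Delta^2)$ triples.

Let $|c|>C_1$. As $ad\equiv1\pmod c$, there are $O(|c|)$ matrices for each such $c$. Suppose that $(t_1,t_1')$ and $(t_2,t_2')$ both occur with the same $\gamma$. The second relation in \eqref{magic} gives $|t_1'-t_2'|\lesssim|t_1-t_2|+s$. Since $\lambda_t$ is a Lipschitz function of $t$, the first relation then gives
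\begin{equation*}
|c||t_1-t_2|\lesssim|t_1-t_2|+\Delta^{-1}.
\end{equation*}
If $C_1$ is large, $t$ is therefore confined to an interval of length $O(1/(|c|\Delta))$, which contains $O(1+\Delta/|c|)$ points of $\mathcal{T}$. The total is
\begin{equation*}
\sum_{0<|c|\lesssim\Delta}|c|(1+\Delta/|c|)\lesssim\Delta^2.
\end{equation*}

\section{Proof of Lemma \ref{pairs}}\label{appB}

Put $\Phi_j=\partial_y^j\Phi/j!$. For $j\geq2$ we have $x_j(\xi)=TH^{-j}\Phi_j(\xi/H)$, and $\Phi_j$ is close to a nonzero multiple of $x^2y^{-j-b}$. In logarithmic coordinates the map $(\Phi_j,\Phi_{j+1})$ is a small $C^1$ perturbation of an invertible affine map on a rectangle. It is therefore bi-Lipschitz for $k\leq j\leq k+1$.

\emph{The bound for $\mathcal{P}_k$.} For fixed $m$, the function $x_k(m,n)$ is monotone in $n$, with derivative of size $H^{-\rho}\leq N_{k+1}^{-k}$ and total variation $O(H^{1-\rho})$. So for fixed $\xi'$ and $m$ there are $O(HN_{k+1}^{-k})$ choices of $n$.

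For the other two bounds put $N=rH^{(l+1-\sigma)/(l+1)}$, so that $N_{l+1}\leq N\lessapprox N_{l+1}$. Write $w=\xi'-\xi$ and $D_j=\Phi_j(\xi'/H)-\Phi_j(\xi/H)$. A pair counted by $\mathcal{P}_l$ satisfies
\begin{equation}
D_k=\frac{zH^k}{T}+O\big((N/H)^{l+1-k}\big),\qquad D_j=O\big((N/H)^{l+1-j}\big)\quad(k<j\leq l),\label{paircond}
\end{equation}
with an integer $z=O(1+|w|H^{-\rho})$.

\emph{The bound for $\mathcal{P}_{k+2}$.} The conditions on $D_{k+1}$ and $D_{k+2}$ give $|w|\lesssim N$, so there are $O(1+NH^{-\rho})$ values of $z$. Given $\xi$ and $z$, the conditions on $D_k$ and $D_{k+1}$ confine $\xi'$ to a disk of radius $O(N^2/H)\lessapprox1$.

\emph{The bound for $\mathcal{P}_{k+1}$.} Here $N^2\leq H$. Let $C_1$ be a large constant, and suppose first that $|w|\leq C_1N$. Given $\xi$, $z$ and $w_1$, the condition on $D_k$ leaves $O(1)$ values of $w_2$. This gives $O(H^2N(1+NH^{-\rho}))$ pairs, which is acceptable because $\rho\leq1/2$.

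Now let $R\leq|w|<2R$, where $R$ is dyadic and $C_1N/2\leq R\leq c_1H$. Put $(x,y)=\xi/H$ and $(u,v)=w/R$, and regard $g=(H/R)D_k$ as a function of $(x,y,u,v)$. Since $c_1$ is small, $g$ is $C^5$-close to a fixed multiple of
\begin{equation*}
g_0=2uxy^{-\kappa}-\kappa vx^2y^{-\kappa-1},\qquad\kappa=k+b\geq4.
\end{equation*}
The conditions \eqref{paircond} become
\begin{equation*}
\partial_yg=O(N/R),\qquad g=\zeta+O\big(N^2/(HR)\big),\qquad\zeta=\frac{zH^{k+1}}{TR}.
\end{equation*}
We have
\begin{equation*}
\partial_yg_0=\kappa xy^{-\kappa-2}\big((\kappa+1)vx-2uy\big).
\end{equation*}
So the first condition forces $u$ and $v$ to have the same sign and to be of size $\asymp1$. After interchanging $\xi$ and $\xi'$ if necessary, they are positive. As a function of $y$, $g_0$ has a nondegenerate critical point at $(\kappa+1)vx/(2u)$. Its critical value is a nonzero multiple of $x^{1-\kappa}u^{\kappa+1}v^{-\kappa}$.

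We split the range of the variables into $O(1)$ small neighborhoods and apply the implicit function theorem in each. Then $g$ has a nearby critical point $y_*(x,u,v)$, and our conditions give
\begin{equation*}
y=y_*+O(N/R),\qquad g(x,y_*,u,v)=\zeta+O(N^2/R^2).
\end{equation*}
In particular $|\zeta|\asymp1$, so there are $O(RH^{-\rho})$ values of $z$. Also, given $m$ and $w$, there are $O(HN/R)$ values of $n$. Solving for $v$, we obtain
\begin{equation}
\big|w_2-RV(m/H,w_1/R)\big|\lesssim N^2/R.\label{surface}
\end{equation}
Here $V$ depends on $\zeta$, has bounded derivatives, and is $C^2$-close to a multiple, of size $\asymp1$, of $x^{(1-\kappa)/\kappa}u^{(\kappa+1)/\kappa}$. The Hessian determinant of $x^{s}u^{t}$ is $st(1-s-t)x^{2s-2}u^{2t-2}$. In our case $st\neq0$ and $s+t=2/\kappa\neq1$, so the Hessian of $V$ is nondegenerate.

Let $W$ be a smooth nonnegative cutoff to the neighborhood under consideration. For $h\neq0$, Poisson summation and stationary phase \cite[Theorem 7.7.5]{Hormander} give
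\begin{align*}
\sum_{m,w_1}W\Big(\frac mH,\frac{w_1}R\Big)e\Big(hRV\Big(\frac mH,\frac{w_1}R\Big)\Big)&\lesssim\frac{HR}{|h|R}\Big(1+\frac{|h|R}H\Big)(1+|h|)\\
&\lesssim H+|h|R.
\end{align*}
We apply \eqref{majorant} with $\delta\asymp N^2/R+H^{-1/2}$. The number of $(m,w_1,w_2)$ satisfying \eqref{surface} is then
\begin{equation*}
\lesssim\delta HR+H+R/\delta\lesssim HN^2+RH^{1/2}.
\end{equation*}
Hence the number of pairs with $|w|\asymp R$ is
\begin{equation*}
\lesssim RH^{-\rho}\cdot\frac{HN}R\cdot\big(HN^2+RH^{1/2}\big)\lesssim H^{2-\rho}N\big(N^2+H^{1/2}\big).
\end{equation*}
Summing over the $O(\log H)$ values of $R$ completes the proof.

\end{document}
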